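\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\def\ee{\mathbb{E}}
\def\rr{\mathbb{R}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\del{\partial}
\def\eps{\varepsilon}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\O{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\T{\mathcal{T}}
\def\En{\mathsf{E}}
\def\mm{\mathfrak{m}}
\def\Var{\mathrm{Var}}
\def\dv{\operatorname{div}}
\def\psiV{\psi^V}
\def\Ls{L_{\mathrm{s}}}

\title{Exact fluctuations of interacting diffusions in equilibrium\\ without the curvature condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Landon, Noack and Sosoe proved that the height function of $N$ stationary diffusions, interacting through a potential $V$ of O'Connell-Yor type, has variance of order $N^{2/3}$ under a curvature condition. We show that this condition always holds in their class, and we determine the fluctuations whenever it fails, for general confining potentials. If the third cumulant of the invariant measure vanishes and the fourth does not, the variance is asymptotic to an explicit multiple of $N^{1/2}(\log N)^{1/4}$. If both vanish, it is asymptotic to a multiple of $N^{1/2}$. In both cases we give a rate of convergence and prove that the height field converges to the Edwards-Wilkinson equation. The potential need not be convex, and the model contains no small parameter.
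\end{abstract}

\section{Introduction}

The free energies of the stationary O'Connell-Yor polymer \cite{OY} solve the triangular system
\begin{equation}\label{eqn:intro}
\d v_j=-V'(v_j-v_{j-1})\,\d t+\d B_j
\end{equation}
with $V(x)=\e^{-x}$. Sepp\"al\"ainen and Valk\'o \cite{SV} showed that their variance in the characteristic direction is of order $N^{2/3}$, as expected in the Kardar-Parisi-Zhang (KPZ) class. For other $V$ there is no polymer, but the increments still have a family of product invariant measures, indexed by a parameter $\theta$.

Landon, Noack and Sosoe \cite{LNS} extended the bound $\O(N^{2/3})$ to a class of convex potentials satisfying $-V'''\geq c_0V''$. They proved the matching lower bound under a curvature condition, namely that the third cumulant of the invariant measure does not vanish. Upper tail estimates under the same condition followed in \cite{LS}, and a lattice counterpart of the theory was developed by Ko{\l}odziejek, Sorensen and Zeng \cite{KSZ}. In these works, zero curvature is treated only when the averaged dynamics is linear. For \eqref{eqn:intro} this means that $V$ is quadratic, and the variance is then of order $N^{1/2}$ \cite[Proposition 2.5]{LNS}.

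The curvature also vanishes in nonlinear systems, for instance whenever the invariant measure is symmetric. The leading nonlinearity is then typically cubic, which is marginal in one dimension. Devillard and Spohn \cite{DS} and Paczuski, Barma, Majumdar and Hwa \cite{PBMH} predicted a variance of order $t^{1/2}(\log t)^{1/4}$ for interfaces of this kind. The closest rigorous work is that of Quastel and Valk\'o \cite{QV} on lattice gases. They bound the Laplace transformed diffusivity between $\log\log\lambda^{-1}$ and $\log\lambda^{-1}$, and show that it is bounded if the cubic term vanishes too. They also record the conjecture that the height is Gaussian on the scale $t^{1/4}(\log t)^{1/8}$, and note that it is beyond their method. For marginal problems in two dimensions, see the $(\log t)^{2/3}$ law of Yau \cite{Yau}, the Gaussian limits in \cite{CMT,CKM,M}, and the works \cite{CMOW,ABK} on diffusion in a critical random drift.

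In this paper we determine the fluctuations of \eqref{eqn:intro} at every point of zero curvature, assuming only that the potential is confining. We prove the predicted logarithmic law with its exact constant, together with the Gaussian limit. We also treat the case where the cubic term vanishes, and we remove the curvature hypothesis from the lower bound of \cite{LNS}.

The couplings of \cite{LNS} rely on the signs of $V''$ and $V'''$, which we do not have. The chaos expansions behind \cite{Yau,CMT} are tied to Bernoulli or Gaussian measures. We instead construct approximate solutions of a fluctuation-dissipation equation, in the sense of Landim and Yau \cite{LY}. They are localized by averaging conditional expectations over boxes, a device from Varadhan's nongradient method \cite{V}. The idea of following the diffusivity from one scale to the next by a differential equation is used in \cite{CMOW,ABK}. The main new step is an estimate of the localization errors at the two ends of a box, which shows that errors from different scales are almost orthogonal.

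\section{Definition of model and statement of results}

Let $B_0,B_1,\dots$ be independent standard Brownian motions, and consider
\begin{equation}\label{eqn:system}
\begin{cases}
\d u_1=-V'(u_1)\d t-\theta\,\d t+\d B_0+\d B_1,\\
\d u_j=(V'(u_{j-1})-V'(u_j))\d t+\d B_j-\d B_{j-1},\qquad j\geq2 .
\end{cases}
\end{equation}
The $u_j(0)$ are independent of each other and of the noise, with law $\nu_\theta(\d x)=Z(\theta)^{-1}\e^{-\theta x-V(x)}\d x$.

\begin{definition}\label{def:conf}
Let $V$ be smooth and $\theta\in\rr$. The pair $(V,\theta)$ is confining if
\[
\liminf_{|x|\to\infty}\,(V'(x)+\theta)\operatorname{sign}(x)>0
\]
and $V'\in L^p(\nu_\theta)$ for all $p<\infty$.
\end{definition}

For such a pair, \eqref{eqn:system} has a unique global solution, and this solution is stationary (Appendix \ref{a:burke}). Potentials of O'Connell-Yor type \cite[Definition 2.1]{LNS} are confining for all $\theta>0$. Polynomials of positive even degree with positive leading coefficient are confining for all $\theta$.

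\subsection{Observable and statement of results}

As in \cite{LNS}, set
\[
W^\theta_{N,t}:=\sum_{j=1}^Nu_j(t)-B_0(t)+\theta t,\qquad \psiV_k(\theta):=\frac{\d^{k+1}}{\d\theta^{k+1}}\log Z(\theta).
\]
Thus $\psiV_1$, $-\psiV_2$ and $\psiV_3$ are the second, third and fourth cumulants of $\nu_\theta$. The curvature condition is $\psiV_2(\theta)\neq0$. Our main result is the following.

\begin{theorem}\label{thm:var}
Let $(V,\theta)$ be confining with $\psiV_2(\theta)=0$, and let $\mathcal N$ be a standard Gaussian. As $t\to\infty$, uniformly in $N\geq1$,
\begin{equation}\label{eqn:main}
\Var(W^\theta_{N,t})=\Big(1+\O\big((\log t)^{-1/100}\big)\Big)\,
\ee\Big|t-N\psiV_1(\theta)+\sqrt{\psiV_1(\theta)\,t\,D(t)}\;\mathcal N\Big|,
\end{equation}
where $D(t)$ is as follows.
\begin{enumerate}
\item If $\psiV_3(\theta)\neq0$, then $\displaystyle D(t)=\frac{|\psiV_3(\theta)|}{\psiV_1(\theta)^2}\Big(\frac{\log t}{3\sqrt3\,\pi}\Big)^{1/2}$.
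\item If $\psiV_3(\theta)=0$, then $D(t)$ is a constant $D_*\in[1,\infty)$, and $D_*=1$ if and only if $V$ is quadratic.
\end{enumerate}
\end{theorem}

In the characteristic direction $t=N\psiV_1(\theta)$, the two cases read
\[
\Var(W^\theta_{N,t})\sim\Big(\frac{4\,\psiV_3(\theta)^2}{3\sqrt3\,\pi^3}\Big)^{1/4}N^{1/2}(\log N)^{1/4}
\qquad\text{and}\qquad
\Var(W^\theta_{N,t})\sim\psiV_1(\theta)\sqrt{\frac{2D_*N}{\pi}} .
\]
The first case includes $V(x)+\theta x=x^4$. The second includes the Gaussian case of \cite{LNS}. It also includes $V(x)+\theta x=ax^4+(1-a)\sqrt{1+x^2}$ for some $a\in(0,1)$, since the fourth cumulant has opposite signs at $a=0$ and $a=1$.

We also identify the limiting field. Let $\mathcal H(a,x)$ solve the Edwards-Wilkinson equation $\del_a\mathcal H=\frac12\del_x^2\mathcal H+\dot{\mathcal W}$. Here $\dot{\mathcal W}$ is space-time white noise and $\mathcal H(0,\cdot)$ is an independent two-sided standard Brownian motion.

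\begin{theorem}\label{thm:clt}
Under the assumptions of Theorem \ref{thm:var}, let $\ell_N=(ND(N))^{1/2}$ and $\overline W=W^\theta-\ee W^\theta$. As $N\to\infty$, the finite dimensional distributions of
\[
(\psiV_1(\theta)\,\ell_N)^{-1/2}\;\overline W_{\lfloor aN+x\ell_N\rfloor,\;aN\psiV_1(\theta)},\qquad a>0,\ x\in\rr,
\]
converge to those of $\mathcal H(a,x)$.
\end{theorem}

Both theorems are proven in Section \ref{sec:main}. They are complemented by the following observation, proven in Appendix \ref{a:psi2}.

\begin{prop}\label{prop:oy}
If $V$ is of O'Connell-Yor type, then $\psiV_2(\theta)<0$ for every $\theta>0$. Hence the lower bound $\Var(W^\theta_{N,t})\geq cN^{2/3}$ of \cite[Theorem 2.6]{LNS} holds without a curvature hypothesis.
\end{prop}

\section{Tools and techniques}

Outside of the appendices we assume $\psiV_2(\theta)=0$. Constants $c,C>0$ may depend on $V$ and $\theta$.

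\subsection{Generator and fluxes}

We work with local functions of $(u_x)_{x\in\mathbb Z}$ under $\nu_\theta^{\otimes\mathbb Z}$. The $L^2$ norm is $\|\cdot\|$, and $H^1$ is the corresponding Sobolev space. We write $\ee_x$ for integration over $u_x$, $\F_I$ for the $\sigma$-algebra generated by $(u_x)_{x\in I}$, and $\tau$ for the shift, $\tau u_x=u_{x+1}$. Let
\[
\chi=\psiV_1(\theta),\quad v=1/\chi,\quad \bar u_x=u_x-\ee u_x,\quad s_x=V'(u_x)+\theta,\quad w_x=s_x-v\bar u_x .
\]
The adjoint of $\del_x=\del/\del u_x$ is $\del_x^*=s_x-\del_x$. For any confining pair, integration by parts gives
\begin{equation}\label{eqn:wmom}
\ee w_0=\ee[w_0\bar u_0]=0,\qquad \ee[w_0\bar u_0^2]=v\psiV_2(\theta),\qquad \ee[w_0\bar u_0^3]=-v\psiV_3(\theta)=:6\gamma .
\end{equation}
Let $\nabla_x=\del_x-\del_{x+1}$. The generator, its symmetric part, and the generator in the moving frame are
\begin{gather*}
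L=\sum_x\big(\tfrac12\nabla_x^2-s_x\nabla_x\big)=-\sum_x\del_x^*\nabla_x=\sum_x\nabla_x^*\del_{x+1},\\
\Ls=-\tfrac12\sum_x\nabla_x^*\nabla_x,\qquad \LL=L+v(1-\tau^{-1}).
\end{gather*}

A \emph{flux} is a finite family $\sigma=(\sigma_y)$ of local $L^2$ functions, such as $\nabla f=(\nabla_yf)$. We set
\[
\dv\sigma=\sum_y\nabla_y^*\sigma_y,\qquad \bar\sigma=\sum_y\tau^{-y}\sigma_y,\qquad|\sigma|_1=\sum_y\|\sigma_y\| .
\]
Identities involving $\del_x^*$ are understood weakly, against local $H^1$ functions. Translating a flux does not change $\bar\sigma$. A function or flux has \emph{range} $R$ if it involves only sites in $[-R,R]$. Let $\G_i=\F_{(-2^i,2^i]}$ for $i\geq0$, let $\G_{-1}$ be trivial, and put $\Delta_i=\ee[\,\cdot\,|\G_i]-\ee[\,\cdot\,|\G_{i-1}]$.

For small $\lambda$, the expectation of a local $X$ under $\nu_{\theta-\lambda}^{\otimes\mathbb Z}$ has an expansion $\sum_kc_k(X)\lambda^k$. For example, it equals $\lambda$ for $X=s_x$. We say that $X$ has \emph{order} $k$ if $c_0=\dots=c_{k-1}=0$, and that $X$ is \emph{null} if all $c_k$ vanish. Testing against $\exp(\lambda\sum u_x)$ shows that $\dv\sigma$, $(1-\tau^x)X$ and $\LL f$ are null.

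The nonlinear part $w$ of the current has the following decomposition. It is a static form of the multiscale Boltzmann-Gibbs principle of Gon\c{c}alves and Jara \cite{GJ}. Put $\mm_j=(1+\gamma^2j)^{1/2}$.

\begin{lemma}\label{lem:static}
For $j\geq0$ we have $w_0=\dv\beta^j+Q_j$, where $\beta^j$ and $Q_j$ involve only sites in $[0,40\cdot2^j]$ and $\ee\beta^j_y=0$. For $i\leq j$ and $p<\infty$ the following hold.
\begin{enumerate}
\item $\sum_y\|\beta^0_y\|_p\leq C_p$, $\ \sum_y\|\beta_y^j-\beta_y^i\|_p\leq C_p(j-i)$ and $\|Q_j\|_p\leq C_p2^{-3j/2}$. If $\gamma=0$, then $\|Q_j\|_p\leq C_p2^{-2j}$.
\item $\|\bar\beta^j-\bar\beta^i\|^2\leq C(\gamma^2(j-i)+2^{-i})$. If $\alpha$ depends only on negative sites, then $\|\overline{\alpha\beta^j}\|\leq C\mm_j\|\alpha\|$.
\item $Q_j$ is orthogonal to $L^2(\F_I)$ for every interval $I$ of length at most $10\cdot2^j$.
\end{enumerate}
\end{lemma}

\subsection{Correctors}

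Our large parameter is an integer $n$, the number of dyadic scales in play. Put
\[
\Lambda=\lceil(\log n)^2\rceil,\qquad K=2^\Lambda,
\]
and write $a\lesssim b$ or $a=\tilde\O(b)$ if $|a|\leq C\Lambda^Cb$. Length scales $\ell$ will satisfy $n^{1/4}\leq\log_2\ell\leq2n$. Thus any power of $\ell$ dominates all powers of $K$, and any power of $K$ dominates all powers of $n$. For local $f$, let
\[
q(f):=\sum_x\ee[fw_x].
\]

\begin{definition}\label{def:corr}
Let $R=\ell/K^5$ and $i=\lfloor\log_2R\rfloor$. A centered $f\in H^1$ is a corrector at scale $\ell$ with defect $\eps$ if there are a flux $J$ and a function $\rho$ such that $f,J,\rho$ have range $R$,
\begin{equation}\label{eqn:corr}
\LL f+\dv J=\rho,\qquad \|\bar J-\bar\beta^i+q(f)\|\leq\eps,
\end{equation}
and
\[
\|f\|\leq K^{-20}\ell^{1/2},\quad |J|_1+|\nabla f|_1\leq K^2,\quad\|\rho\|\leq K^{-1}\ell^{-3/2},\quad|q(f)|+\eps\leq n^2 .
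\]
\end{definition}

A corrector allows us to replace $w_x$ by $q(s_x-s_{x+1})$ at scale $\ell$. This multiplies the diffusivity by $D=1+2q$, and the replacement is accurate if $\eps^2\ll D$.

We obtain correctors by solving $-LF=\sum_xw_x$ up to distance $2^n$ and cutting the solution off at a scale $2^j$. When $\gamma\neq0$, the squared defect is about $n$ times the energy of $F$ at that scale. There are $n$ scales and the total energy is about $D$, so a single cutoff gives $\eps^2\approx D$, which just fails. Averaging $M$ cutoffs gains a factor $M$ by orthogonality. We then test the equation for $F$ against a corrected cubic polynomial, and find that $D^2$ grows linearly in $\log\ell$.

\subsection{Organization of the remainder of the paper}

Section \ref{sec:main} proves the theorems, assuming two propositions stated there. Section \ref{sec:aux} contains the flux constructions and proves Lemma \ref{lem:static} and Proposition \ref{prop:two}. Correctors are constructed in Section \ref{sec:corr}. In Section \ref{sec:growth} we compute $q$ and prove Proposition \ref{prop:good}. The appendices treat time reversal and Proposition \ref{prop:oy}.

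\subsection{Future perspectives}

We prove nothing about $\psiV_2(\theta)\neq0$ outside the class of \cite{LNS}. Nor do we treat the crossover in which $\theta$ approaches a zero of $\psiV_2$ as $N$ grows. The exponent $1/100$ in \eqref{eqn:main} has not been optimized.

\section{Proof of main results}\label{sec:main}

The first input is the existence of accurate correctors.

\begin{prop}\label{prop:good}
Let $D(\cdot)$ be as in Theorem \ref{thm:var}, for a suitable $D_*$ with the stated properties. For all large $n$ there is an $f$ which is a corrector at every scale $\ell\in[2^nK^{61},2^nK^{69}]$, such that $D:=1+2q(f)$ and the defect $\eps$ satisfy
\[
\eps\leq Cn^{-1/96}D^{1/2},\qquad \frac{1+\|\overline{\nabla f}\|^2}{D}=1+\O(n^{-1/96}),\qquad\frac{D}{D(4^n)}=1+\O(n^{-1/96}).
\]
\end{prop}

The second input is a two-scale expansion. A \emph{profile} is a smooth function supported in $[-C\Lambda,C\Lambda]$ whose derivatives of each order are bounded uniformly in $n$. Let $\phi,\mu$ be profiles, let $z\in\rr$, and let $H$ be a polynomial or a multiple of $\e^{\mathrm i\cdot}$, with bounded degree and coefficients. Set
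\[
\xi=\xi[\phi]=\ell^{-1/2}\sum_y\phi\Big(\frac{y-z}\ell\Big)\bar u_y,\qquad g_x=\ell^{-1}\mu\Big(\frac{x-z}\ell\Big)H(\xi).
\]
Fix a smooth $\varrho$ which is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. Define $\xi^x$ by inserting the factor $\varrho(K(y-x)/\ell)$ in the sum defining $\xi$. Let $g_x^\circ$ be $g_x$ with $\xi$ replaced by $\xi^x$. It does not depend on the sites within distance $\ell/K$ of $x$.

We say that $X$ has \emph{size} $\delta$ if $X=\dv\sigma+r$, where $\sigma$ and $r$ involve only sites within $C\Lambda\ell$ of $z$ and $\ell\max_y\|\sigma_y\|+\ell^{3/2}\|r\|\leq\delta$. It is \emph{negligible} if it has size $K^{-c}$.

\begin{prop}\label{prop:two}
Let $f$ be a corrector at scale $\ell$ with defect $\eps$. Put $q=q(f)$ and $\tilde f=\sum_xg_x^\circ\tau^xf$.
\begin{enumerate}
\item The sum $\sum_xg_xw_x$ has size $\tilde\O(n)$.
\item We have $\|\tilde f\|\lesssim K^{-20}\ell^{1/2}$ and
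\[
(L+v\del_z)\tilde f+\sum_xg_xw_x=q\dv g+\dv\sigma+r .
\]
Here $\sigma$ and $r$ involve only sites within $C\Lambda\ell$ of $z$, and
\[
\ell\max_y\|\sigma_y\|\lesssim\eps+|\gamma|+K^{-c},\qquad\ell^{3/2}\|r\|\lesssim|\gamma|+K^{-c}.
\]
If $|\ee H(\xi)|\leq K^{-1}$, then also $\|\ee[\bar\sigma|\G_k]-\ee\bar\sigma\|\leq K^{-c}$ whenever $2^k\leq\ell/K^6$.
\item Let $G=\ell^{1/2}H_0(\xi)$, and take $H=H_0'$, $\mu=-\phi'$. Then, with $\sigma$ and $r$ obeying the estimates in (2),
\begin{equation}\label{eqn:two}
(L+v\del_z)(G-\tilde f)=(1+2q)\Ls G+\dv\sigma+r .
\end{equation}
Moreover $\|\Ls G\|\lesssim\ell^{-3/2}$ and, up to a negligible term,
\begin{equation}\label{eqn:ou}
2\Ls G=\ell^{-3/2}\big(H_0''(\xi)\|\phi'\|_{L^2(\rr)}^2+vH_0'(\xi)\,\xi[\phi'']\big).
\end{equation}
\end{enumerate}
\end{prop}

Below, $\phi_0$ is the standard Gaussian density, cut off smoothly between $|x|=\Lambda/2$ and $|x|=\Lambda$ and normalized to have mass one. The cutoff changes each derivative by $\O(K^{-10})$.

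\subsection{Proof of Theorem \ref{thm:var}}

By Lemma \ref{lem:burke}, we may extend the system as far to the left as needed. We then have centered heights $h_x(t)$ with $h_0(0)=0$, $h_x-h_{x-1}=\bar u_x$, $\d h_x=-s_x\d t+\d B_x$, and $h_N(t)=\overline W_{N,t}$.

Write $T$ for the time in the statement. Let $n$ be the largest integer with $2^nK^{65}\leq T^{1/2}$, and take $f$ and $D$ from Proposition \ref{prop:good}. We may assume that $f$ is a constant plus a $C_c^\infty$ function. Indeed, since $L=\sum\nabla_x^*\del_{x+1}$, approximating $f$ in $H^1$ changes $J$ and $\rho$ by arbitrarily little. Let $\ell_*=(vDT)^{1/2}$. For $\kappa\in[1/n,n]$ and $0\leq t\leq T$, set
\begin{gather*}
\ell(t)^2=\kappa^2\ell_*^2+vD(T-t),\qquad z(t)=N-v(T-t),\\
\mu_x(t)=\int_{x-1/2}^{x+1/2}\phi_0\Big(\frac{y-z}{\ell}\Big)\frac{\d y}\ell,\qquad Y^\kappa(t)=\sum_x\mu_x(t)h_x(t).
\end{gather*}
Note that $\sum_x\mu_x=1$. Summing by parts, the drift of $Y^\kappa$ is
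\[
-\sum_x\mu_xw_x+q\dv\mu-q\sum_x(\mu_x-\mu_{x-1})w_x+\sum_xk_xh_x,
\]
where $k_x=\del_t\mu_x+v(\mu_{x+1}-\mu_x)+qv(\mu_{x+1}-2\mu_x+\mu_{x-1})$. The third term is negligible by Proposition \ref{prop:two}(1). So is the fourth, because $\sum k_x=0$ and, by the heat equation for the Gaussian, $|k_x|\leq K^{-1}\ell^{-3}$.

Apply Proposition \ref{prop:two}(2) with $H=1$ and $g_x=\mu_x$. The variation of $\ell(t)$ adds to $\del_t\tilde f$ a term of norm $\tilde\O(D\ell^{-2}\|f\|)$, which is negligible. Hence the drift of $Y^\kappa-\tilde f$ has size $\tilde\O(n^{-1/96}D^{1/2})$. We have
\[
\int_0^T\ell^{-1}\d t\leq C\ell_*/D,\qquad\int_0^T\ell^{-3/2}\d t\leq C\ell_*^{1/2}/D .
\]
Therefore It\^o's formula and \eqref{eqn:ito} give
\begin{equation}\label{eqn:mart}
\big\|Y^\kappa(T)-Y^\kappa(0)-\mathcal M^\kappa\big\|\leq Cn^{-1/100}\ell_*^{1/2},\qquad
\mathcal M^\kappa=\sum_y\int_0^T(\mu_y-\nabla_y\tilde f)\,\d B_y .
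\end{equation}

Next, $\|\nabla_y\tilde f-\mu_y\tau^y\overline{\nabla f}\|\leq CR\ell^{-2}|\nabla f|_1\leq CK^{-3}\ell^{-1}$, and $\ee\overline{\nabla f}=0$. Thus
\begin{equation}\label{eqn:martvar}
\|\mathcal M^\kappa\|^2=(1+\O(n^{-1/96}))\int_0^T\frac{D\,\d t}{2\sqrt\pi\,\ell(t)}=(1+\O(n^{-1/96}))\frac{\chi}{\sqrt\pi}\big(\ell(0)-\ell(T)\big).
\end{equation}
Since the increments of $h$ at a fixed time are independent, $\|Y^\kappa(T)-h_N(T)\|^2\leq C\kappa\ell_*$. For the same reason, if $X,X'$ are independent with law $\mu(0)$, then
\[
\|Y^\kappa(0)\|^2=\chi\big(\ee|X|-\tfrac12\ee|X-X'|\big).
\]

Take $\kappa=1/n$. Up to errors $\O(\ell_*/n)$ we have $\frac12\ee|X-X'|=\ell_*/\sqrt\pi$ and $\ee|X|=\ee|N-vT+\ell_*\mathcal N|\geq c\ell_*$. As $Y^\kappa(0)$ and $\mathcal M^\kappa$ are orthogonal, we conclude that
\[
\Var(W^\theta_{N,T})=(1+\O(n^{-1/100}))\,\chi\,\ee|N-vT+\ell_*\mathcal N| .
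\]
Since $\log4^n=\log T+\O(\Lambda)$, this is \eqref{eqn:main}. \qed

\subsection{Proof of Theorem \ref{thm:clt}}

Choose $n$, $f$, $D$ and $\ell_*$ as above for $T=\chi N$, so that $\ell_*/\ell_N\to1$. Fix finitely many points $(a_k,x_k)$ and a number $\kappa\geq1$. Using this one corrector, let $Y_k^\kappa$ be the process above for the $k$th point, with final time $T_k=a_k\chi N$. Put $\xi_k=\ell_*^{-1/2}(Y_k^{1/\kappa}-Y_k^\kappa)$. By \eqref{eqn:mart} and \eqref{eqn:martvar}, the $k$th centered height divided by $\ell_*^{1/2}$ equals
\begin{equation}\label{eqn:split}
\ell_*^{-1/2}Y_k^{1/\kappa}(0)+\xi_k(T_k)-\xi_k(0)
\end{equation}
up to an error $\O(\kappa^{-1/2})+o(1)$ in $L^2$.

Let $t_1<t_2$ be consecutive elements of $\{0\}\cup\{T_k\}$, and let $\xi(t)$ be a real linear combination of the $\xi_k$ with $T_k\geq t_2$. The weights in $\xi_k$ sum to zero. Summing by parts, $\xi(t)=\xi[\phi_t]$ with $\ell=\ell_*$ and $z=vt$, for profiles satisfying
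\[
\del_t\phi_t=-\frac{vD}{2\ell_*^2}\big(\phi_t''+\O(K^{-5})\big).
\]
Let $G_t=\ell_*^{1/2}\exp(\mathrm i\xi(t)+\frac\chi2\|\phi_t\|_{L^2(\rr)}^2)$. By \eqref{eqn:ou}, the derivative of $G_t$ through $\phi_t$ cancels $D\Ls G_t$ up to a negligible term. The derivative of $\tilde f$ through $\phi_t$ is again negligible. So by \eqref{eqn:two} and \eqref{eqn:ito}, the integrated drift of $G_t-\tilde f$ is $o(\ell_*^{1/2})$ in $L^2$.

It follows that the conditional expectation of $\e^{\mathrm i(\xi(t_2)-\xi(t_1))}$, given the process up to time $t_1$, is
\[
\exp\Big(-\frac\chi2\int_{t_1}^{t_2}\|\phi_t'\|^2_{L^2(\rr)}\frac{\d t}{\chi N}\Big)+o(1)\qquad\text{in }L^2 .
\]
Iterating over the intervals, the increments in \eqref{eqn:split} are asymptotically jointly Gaussian and independent of the initial data. The terms $Y_k^{1/\kappa}(0)$ obey the classical central limit theorem.

Finally, let $\kappa\to\infty$. In the time variable $a=t/(\chi N)$, the function $-\phi_t'$ associated with $\xi_k$ converges in $L^2(\d a\,\d x)$ to the heat kernel of variance $a_k-a$ centered at $x_k$. The two parts of \eqref{eqn:split} thus converge to $\sqrt\chi$ times the two terms of Duhamel's formula for $\mathcal H(a_k,x_k)$. \qed

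\section{Proofs of auxiliary results}\label{sec:aux}

\subsection{Explicit fluxes; proof of Lemma \ref{lem:static}}

Let $\nu$ be the density of $\nu_\theta$. For a centered function $b$ of one variable, put
\[
\T b(x)=\nu(x)^{-1}\int_x^\infty b\,\d\nu_\theta=-\nu(x)^{-1}\int_{-\infty}^xb\,\d\nu_\theta ,
\]
so that $\del^*\T b=b$. By Definition \ref{def:conf}, $\nu(y)/\nu(x)\leq C\e^{-c|y-x|}$ when $x$ lies between $0$ and $y$. Young's inequality, applied to $|b|\nu^{1/p}$, shows that $\T$ is bounded on $L^p$ for $1<p<\infty$. In particular $\nu_\theta$ satisfies a Poincar\'e inequality. We write $\T_x$ for $\T$ acting on $u_x$.

For an interval $I$, let $s_I$ be the average of $s_x$ over $I$, and let $\pi_I(y)$ be the fraction of $I$ lying strictly to the right of $y$. Since $\del_x^*-\del_{x'}^*=\sum_{x\leq y<x'}\nabla_y^*$,
\begin{equation}\label{eqn:move}
\del_x^*b-bs_I=\dv\big(b\,\pi_I\mathbf 1_{[x,\infty)}\big),\qquad b(s_I-s_{I'})=\dv\big(b(\pi_{I'}-\pi_I)\big),
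\end{equation}
provided that $x<\min I$ and that $b$ does not depend on the sites of $I$, respectively of $I\cup I'$.

These fluxes are \emph{elementary}: they have the form $\sigma_y=c_yb$, where the $c_y\in[-1,1]$ are constants, at most $m$ of which are nonzero. For such a flux,
\begin{equation}\label{eqn:elem}
|\sigma|_1\leq m\|b\|,\qquad\|\ee[\bar\sigma|\G_i]-\ee\bar\sigma\|\leq C(m2^i)^{1/2}\|b\| .
\end{equation}
Indeed, let $\Pi_y$ project onto the centered functions of the sites in $(y-2^i,y+2^i]$. These projections are mutually orthogonal within each residue class modulo $2^{i+1}$. So $\sum_y\|\Pi_yb\|^2\leq2^{i+1}\|b\|^2$, and Cauchy-Schwarz gives \eqref{eqn:elem}.

Let $I_i=[4\cdot2^i,5\cdot2^i)$ and $P_j^k=s_{I_j}\cdots s_{I_{j+k-1}}$, so that $\|P_j^k\|_p\leq C_p2^{-jk/2}$ for $k\leq 4$. Let $b$ depend only on sites $x\leq0$, with $(\del_0^*)^mb\in L^2$ for $m<k$. We apply the first identity of \eqref{eqn:move} $k$ times. We then repeatedly move the leftmost block past the others, using the second identity. This gives
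\begin{equation}\label{eqn:leap}
(\del_0^*)^kb=\dv\Big(\sigma^{\rm in}+\sum_{0\leq i<j}\sigma^i\Big)+bP_j^k,\qquad\sigma^i=bP_{i+1}^{k-1}(\pi_{I_{i+k}}-\pi_{I_i}),
\end{equation}
where $\sigma^{\rm in}=\sum_{m<k}((\del_0^*)^{k-1-m}b)P_0^m\pi_{I_m}\mathbf 1_{[0,\infty)}$. Note that $\sum_y\|\sigma_y^i\|_p\leq C_p2^{i(3-k)/2}\|b\|_p$.

\begin{proof}[Proof of Lemma \ref{lem:static}]
By \eqref{eqn:wmom}, $w_0$, $\T w_0$ and $\T^2w_0$ are centered and $\ee\T^3w_0=\gamma$. Use \eqref{eqn:leap} with $b=\T^kw_0$, where $k=3$ if $\gamma\neq0$ and $k=4$ if $\gamma=0$. All claims are then immediate, except (2) for $k=3$.

In that case $\overline{\alpha\sigma^i}$ is a sum of terms $Ys_xs_{x'}$, where $Y$ depends only on sites to the left of $x$ and $6\cdot2^i<x'-x<12\cdot2^i$. Terms with different pairs $(x,x')$ are orthogonal. Hence the $\overline{\alpha\sigma^i}$ are mutually orthogonal, and each has norm at most $C\|\alpha\|$.
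\end{proof}

\subsection{Fluxes for general functions}

The next lemma takes the place of a spectral gap estimate.

\begin{lemma}\label{lem:push}
Let $r\in L^2$ have range $C\ell$, where $\ell=2^j$. Then $|c_k(r)|\leq C\ell^{k/2}\|r\|$ for $k\leq3$, and the following hold.
\begin{enumerate}
\item If $r$ has order $4$ and $R\geq C\ell$, then $r=\dv\sigma+r'$, where $\sigma,r'$ have range $R$ and
\[
\|r'\|\leq C(\ell/R)^{7/4}\|r\|,\qquad|\sigma|_1\leq C\ell^{3/2}\|r\|,\qquad\|\Delta_i\bar\sigma\|\leq C2^{-|i-j|/4}\ell^{3/2}\|r\| .
\]
\item In general $(\tau^{-\ell}-1)r=\dv\sigma+r'$, where $\sigma,r'$ have range $CK\ell$ and
\[
|\sigma|_1\leq CK\ell^{3/2}\|r\|,\qquad\|\bar\sigma-\ee\bar\sigma\|+(K\ell)^{3/2}\|r'\|\leq CK^{-1/2}\ell^{3/2}\|r\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_0=r$, and define recursively
\[
b_{k,x}=\T_x\big(\ee[r_k|\F_{(-\infty,x]}]-\ee[r_k|\F_{(-\infty,x)}]\big),\qquad r_{k+1}=\sum_xb_{k,x}.
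\]
Then $r_k-\ee r_k=\sum_x\del_x^*b_{k,x}$ and $\sum_x\|b_{k,x}\|\leq C\ell^{1/2}\|r_k\|$. Take $m$ so large that $I_{j+m}$ lies to the right of the sites of $r$. By \eqref{eqn:move}, $(r_k-\ee r_k)P^k_{j+m}$ and $r_{k+1}P^{k+1}_{j+m}$ differ by a divergence. Therefore
\begin{equation}\label{eqn:push}
r=\dv\sigma+\sum_{k=0}^3(\ee r_k)P_{j+m}^k+r_4P_{j+m}^4,\qquad\|r_4P^4_{j+m}\|\leq C2^{-2m}\|r\| .
\end{equation}
Here $\sigma$ is a sum of elementary fluxes on $C2^m\ell$ sites, whose functions $b$ have norms summing to at most $C\ell^{1/2}\|r\|$. Taking tilted expectations shows that $\ee r_k=c_k(r)$, which proves the bound on $c_k$.

(1) Fix $m$ to be a large constant and iterate \eqref{eqn:push} until the range is comparable to $R$. The remainder has order $4$ at each step. When its range is $2^{j'}$, its norm is at most $C2^{-7(j'-j)/4}\|r\|$. By \eqref{eqn:elem}, the flux produced at that step has $|\cdot|_1$ at most $C2^{-(j'-j)/4}\ell^{3/2}\|r\|$. Its contribution to $\Delta_i\bar\sigma$ vanishes for $i>j'+C$, and gains a factor $2^{(i-j')/2}$ otherwise. Summing over the steps gives (1).

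(2) Apply $\tau^{-\ell}-1$ to \eqref{eqn:push} with $m=\Lambda$. The first term yields a flux with $\bar\sigma=0$, and the last term is $r'$. For $1\leq k\leq 3$, shift the blocks of $P^k_{j+\Lambda}$ one at a time using \eqref{eqn:move}. This writes $(\tau^{-\ell}-1)P^k_{j+\Lambda}$ as the divergence of a flux with $|\cdot|_1\leq C\ell(K\ell)^{-(k-1)/2}$, which is deterministic for $k=1$. The bound on $c_k$ finishes the proof.
\end{proof}

\subsection{Two-scale expansion; proof of Proposition \ref{prop:two}}

Let $R$ and $i$ be as in Definition \ref{def:corr}, and write $\beta^k_{x,y}=\tau^x\beta^k_{y-x}$. For smooth multipliers $m_x$, Lemma \ref{lem:static} and the product rule give
\begin{equation}\label{eqn:prod}
\sum_xm_xw_x=\dv\Big(\sum_xm_x\beta^k_{x,\cdot}\Big)+\sum_{x,y}\beta^k_{x,y}\nabla_ym_x+\sum_xm_x\tau^xQ_k .
\end{equation}
In every $L^p$ we have
\[
g_x\lesssim\ell^{-1},\qquad\nabla_yg_x\lesssim\ell^{-5/2},\qquad g_x-g_x^\circ\lesssim K^{-1/2}\ell^{-1},\qquad g^\circ_{x+1}-g_x^\circ\lesssim K\ell^{-2}.
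\]

\emph{Step 1: the current.} Take $m=g$ and $k=\lfloor\log_2\ell\rfloor$ in \eqref{eqn:prod}. H\"older's inequality gives (1).

Now split $\beta^k=\beta^i+(\beta^k-\beta^i)$. As $k-i\lesssim1$, the second part and $Q_k$ contribute a term of size $\tilde\O(1)$. Its flux is a sum of elementary fluxes coming from the $\sigma^{i'}$ of \eqref{eqn:leap} with $i'\geq i$. By \eqref{eqn:elem} it satisfies the last estimate in (2). If $\gamma=0$, we take $k=i$ instead, and then the term with $Q_i$ is negligible.

It remains to treat $\beta^i$. Its contribution to the middle sum in \eqref{eqn:prod} is
\[
H'(\xi)\sum_x\ell^{-1}\mu\Big(\frac{x-z}\ell\Big)Y_x,\qquad Y_x=\sum_y\beta^i_{x,y}\nabla_y\xi .
\]
The $Y_x$ are centered and $CR$-dependent, with $\|Y_x\|_4\leq Cn\ell^{-3/2}$. This contribution therefore has norm $\tilde\O(n(R/\ell)^{1/2}\ell^{-3/2})$, and is negligible. In the flux we may replace $g_x$ by $g_y^\circ$ with a negligible error. So $\beta^i$ contributes $\dv(g_y^\circ\tau^y\bar\beta^i)_y$ up to negligible terms.

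\emph{Step 2: the corrector.} Translates of $f$, $J$ and $\rho$ by $x$ will only be multiplied by functions of sites at distance at least $\ell/(2K)$ from $x$. The $L^2$ norms of these products factor by independence. In particular $\|\tilde f\|\lesssim\|f\|$. There is also no cross term in $L(g_x^\circ\tau^xf)$, so summation by parts gives
\[
(L+v\del_z)\tilde f=\sum_xg_x^\circ\tau^x\LL f+\sum_x(\tau^xf)\,\Gamma_x,\qquad\Gamma_x=(L+v\del_z)g_x^\circ+v(g_{x+1}^\circ-g_x^\circ).
\]
By \eqref{eqn:corr}, the first sum is $-\dv(g_y^\circ\tau^y\bar J)_y$ plus a term of size $\tilde\O(KR|J|_1/\ell+\ell^{3/2}\|\rho\|)$, which is negligible.

For the second sum, write $\xi^x=\sum_y\varphi(x,y,z)\bar u_y$, and let $\varphi'$ be the derivative of $\varphi$ in its second argument. The function $\varphi$ is invariant under a common translation of its arguments. It is $\O(\ell^{-1/2})$, and each derivative costs a factor $CK/\ell$. Taylor expansion shows that the transport terms cancel, leaving
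\[
\Gamma_x=\ell^{-1}\mu\Big(\frac{x-z}\ell\Big)H'(\xi^x)\sum_y\varphi'(x,y,z)\,w_y+\tilde\O(K^2\ell^{-3})\qquad\text{in }L^2 .
\]
Apply \eqref{eqn:prod} with $k=i$ to the sum over $y$. Only sites with $|y-x|\geq\ell/K$ occur, so no derivative falls on $\tau^xf$. By the triangle inequality, $\sum_x(\tau^xf)\Gamma_x$ has size
\[
\tilde\O\Big(\ell^{-1/2}\|f\|\big(nK^2+K(\ell/R)^{3/2}\big)\Big),
\]
which is negligible.

\emph{Step 3: conclusion.} Let $\mathfrak e=\bar J-\bar\beta^i+q$. The main fluxes of Steps 1 and 2 add up to $qg_y^\circ-g_y^\circ\tau^y\mathfrak e$. The term $q\dv(g^\circ-g)$ is negligible. By independence, $\|g_y^\circ\tau^y\mathfrak e\|\lesssim\eps/\ell$ and, for $2^k\leq\ell/K^6$,
\[
\ee[(\tau^{-y}g_y^\circ)\mathfrak e\,|\,\G_k]=\ee[g_y^\circ]\,\ee[\mathfrak e|\G_k].
\]
If $|\ee H(\xi)|\leq K^{-1}$, then $\ee g_y^\circ\lesssim K^{-1/2}\ell^{-1}$. This proves (2).

For (3), we have $\del_zG=\sum_xg_x\bar u_x$ and $\nabla_xG=g_x+\tilde\O(\ell^{-2})$. Moreover
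\[
(L-\Ls)G=-\tfrac12\sum_xs_x(\nabla_x+\nabla_{x-1})G=-\sum_xg_xs_x+\tilde\O(\ell^{-2}).
\]
Thus $(L+v\del_z)G=\Ls G-\sum_xg_xw_x$ and $\dv g=-2\Ls G$, up to negligible terms. Now (2) gives \eqref{eqn:two}. Finally, with $\phi_x=\phi((x-z)/\ell)$,
\[
2\Ls G=\ell^{1/2}H_0''(\xi)\sum_x(\nabla_x\xi)^2+H_0'(\xi)\sum_x(\phi_{x+1}-2\phi_x+\phi_{x-1})s_x .
\]
This has norm $\tilde\O(\ell^{-3/2})$. Substituting $s_x=v\bar u_x+w_x$ and using (1) gives \eqref{eqn:ou}. \qed

\section{Construction of correctors}\label{sec:corr}

\subsection{A finite range equation}

For a centered local $F\in H^1$, put $(F,X)=\sum_x\ee[X\tau^xF]$ and $\overline{\del F}=\sum_x\tau^{-x}\del_xF$. Then $\overline{\nabla F}=(1-\tau)\overline{\del F}$, and
\[
(F,\tau X)=(F,X),\qquad(F,\dv\sigma)=\ee[\overline{\nabla F}\,\bar\sigma],\qquad(F,-Lg)=\ee[\overline{\del F}\;\overline{\nabla g}].
\]
In particular $(F,-LF)=\frac12\|\overline{\nabla F}\|^2$.

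Consider the space of $g\in H^1$ depending on the sites of $[-2^n,0]$, with $\ee_0g=0$ and $\ee\del_0g=0$. For such $g$ the terms of $\overline{\del g}$ are orthogonal and centered. By the Poincar\'e inequality, $\|\overline{\del g}\|$ is therefore equivalent to the $H^1$ norm. With $m=2^{n+2}$, independence gives
\[
\sqrt2\,\|\overline{\del g}\|=\|(1-\tau^m)\overline{\del g}\|\leq m\|\overline{\nabla g}\| .
\]
The Lax-Milgram theorem thus provides an $F$ in this space such that, with $\zeta=\overline{\nabla F}$,
\begin{equation}\label{eqn:gal}
\sum_x\ee[\del_xg\,\tau^x\zeta]=q(g)
\end{equation}
for all $g$ in the space.

Both sides of \eqref{eqn:gal} are translation invariant in $g$, and they vanish for $g=1$ and $g=\bar u_0$. Decomposing $g$ into martingale increments, we see that \e\-quation \eqref{eqn:gal} holds for every $g\in H^1$ depending on an interval of length $2^n$. The reflection $x\mapsto1-x$ exchanges $L$ and its adjoint. So for the same $g$, the reflection $F^*$ of $F$ satisfies
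\begin{equation}\label{eqn:adj}
(F^*,-Lg)=q(g).
\end{equation}

Define the total energy, the energy near scale $2^j$, and the truncated current by
\[
\En=\|\zeta\|^2,\qquad e_j=\sum_{i\geq0}2^{-|i-j|/4}\|\Delta_i\zeta\|,\qquad q_j=(F,w_0-Q_j)=\ee[\zeta\bar\beta^j].
\]
Then $\sum_je_j^2\leq C\En$ and $e_{j\pm1}\leq2e_j$. The $e_j$ are the same for $F^*$. Lemma \ref{lem:static} and \eqref{eqn:gal} give
\begin{equation}\label{eqn:apriori}
q_n=q(F)=\En/2,\qquad|q_j|\leq C\mm_j\En^{1/2},\qquad\En\leq C\mm_n^2 .
\end{equation}

\begin{lemma}\label{lem:poinc}
If $r$ has range $C2^j$ and order $3$, then
\[
|(F,r)|+|(F^*,r)|\leq Ce_j2^{3j/2}\|r\|+Cn^2|c_3(r)| .
\]
In particular, $|q_{j+1}-q_j|+|(F^*,w_0-Q_j)-q_j|\leq Ce_j$.
\end{lemma}

\begin{proof}
Suppose first that $c_3(r)=0$. Apply Lemma \ref{lem:push}(1) with $R\to\infty$. We have $|\ee[\zeta\bar\sigma]|\leq\sum_i\|\Delta_i\zeta\|\|\Delta_i\bar\sigma\|$ because $\ee\zeta=0$, and $|(F,r')|\leq CR\|F\|\|r'\|\to0$.

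In general, subtract $c_3(r)P_j^3$. Since $(F,P_i^3)=0$ for $i\geq n$, the first case gives $|(F,P_j^3)|\leq C\sum_{i\leq n}e_i\leq Cn^2$. The argument for $F^*$ is the same. For the last claim, note that $Q_j$ differs from $Q_{j+1}$, and from its own reflection, by null functions.
\end{proof}

\subsection{Localization}

The following is the central estimate of the paper.

\begin{prop}\label{prop:loc}
Let $\mathcal I\subset[n^{1/4},n-10]$ consist of $M\geq n^{1/4}$ consecutive integers, the largest being $j_1$, and let $A=\sum_{j\in\mathcal I}e_j^2$. There is an $f$ which is a corrector at every scale in $[2^{j_1}K^{60},2^{j_1}K^{70}]$, with defect $\eps$ satisfying
\begin{equation}\label{eqn:defect}
\eps^2\leq C\Big(\frac{\mm_n^2A}{M^2}+\frac{1+\En}M+\gamma^2M\Big).
\end{equation}
Moreover,
\begin{gather}
\Big|q(f)-\frac1M\sum_{j\in\mathcal I}q_j\Big|\leq CA^{1/2},\qquad\|\overline{\nabla f}\|\leq\|\ee[\zeta|\G_{j_1+3}]\|+CA^{1/2},\label{eqn:qf}\\
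\big|\|\overline{\nabla f}\|^2-2q(f)\big|\leq2\eps\|\overline{\nabla f}\|+K^{-1}.\label{eqn:energy}
\end{gather}
\end{prop}

\begin{proof}
Let $R\in[2^{j_1}K^{55},2^{j_1}K^{65}]$ be the range in Definition \ref{def:corr}. In Steps 1--4 we fix $j\in\mathcal I$ and write $\ell=2^j$.

\emph{Step 1: one cutoff.} Let $\mathcal B=[-100\ell,100\ell]$. Let $\Psi$ be $\sum_x\ee[\tau^xF|\F_{\mathcal B}]$, minus its orthogonal projection onto the polynomials of degree at most $3$ in $\sum_{\mathcal B}u_x$. Then $\Psi$ has order $4$ and $\|\Psi\|^2=(F,\Psi)$. By Lemma \ref{lem:poinc},
\begin{equation}\label{eqn:Psi}
\|\Psi\|\leq Ce_j\ell^{3/2}.
\end{equation}
For $x,x+1\in\mathcal B$ we have $\nabla_x\Psi=\ee[\tau^x\zeta|\F_{\mathcal B}]$. Put $\Psi_{a,b}=\ee[\Psi|\F_{[a,b]}]$. The subtracted polynomial is symmetric, so $\tau\Psi_{a,b}=\Psi_{a+1,b+1}$ for boxes inside $\mathcal B$. Writing $\mathrm{Av}$ for the average over $a\in[-2\ell,-\ell)$ and $b\in[\ell,2\ell)$, define
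\[
f^j=\ell^{-1}\mathrm{Av}\,(\Psi_{a-\ell,b}-\Psi_{a,b}).
\]
Then $\ee f^j=0$ and $\|f^j\|\leq Ce_j\ell^{1/2}$. Also
\begin{equation}\label{eqn:qfj}
q(f^j)=\ee[\Psi w_0]=q_j+\ee[\Psi Q_j]=q_j+\O(e_j).
\end{equation}

\emph{Step 2: boundary terms.} For a box $[a,b]$, introduce
\begin{gather*}
d=\Psi_{a,b}-\Psi_{a,b-1},\qquad y=\del_b\Psi_{a,b},\qquad\alpha=\ee_by=\ee_b[s_bd],\\
\omega=\ee[\tau^b\zeta|\F_{[a,b]}],\qquad p=\ee_b[w_b\Psi_{a,b}].
\end{gather*}
At the left end, introduce $d'=\Psi_{a-1,b}-\Psi_{a,b}$, $\ y'=\del_{a-1}\Psi_{a-1,b}$, $\ \alpha'=\ee_{a-1}y'$, $\ \omega'=\ee[\tau^{a-1}\zeta|\F_{[a,b]}]$ and $p'=\ee_{a-1}[w_{a-1}\Psi_{a-1,b}]$. We add the subscripts $a,b$ when needed. Note that
\begin{equation}\label{eqn:step}
y_{a,b}=\alpha_{a,b+1}+\omega_{a,b},\qquad\del_a\Psi_{a,b}=\alpha'_{a,b}-\omega'_{a,b}.
\end{equation}
Equation \eqref{eqn:gal} says that $\sum_{x=a}^{b-1}\del_x^*\nabla_x\Psi_{a,b}+\del_b^*\omega=\sum_{x=a}^bw_x$. Consequently
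\begin{equation}\label{eqn:box}
\LL\Psi_{a,b}+\sum_{x=a}^bw_x=\Xi_{a,b}+\Xi'_{a,b}+v\,(d'_{a,b}-d'_{a,b-1}),
\end{equation}
where $\Xi=\del_b^*(\omega-y)+vd$ and $\Xi'=\del_{a-1}^*(\alpha'-\omega')-vd'$.

Let $\hat d=d-\alpha\bar u_b$. Then $\ee_b\hat d=0$ and $\del_b\hat d=y-\alpha$. Since $\ee_b[s_b\hat d\,]=0$, we have $v\ee_b\T_b\hat d=v\ee_b[\bar u_b\hat d\,]=-p$. The same holds for $\hat d'=d'-\alpha'\bar u_{a-1}$. Thus
\begin{equation}\label{eqn:Xi}
\Xi=-\alpha w_b+\del_b^*m+\del_b^*(\omega-p),\qquad\Xi'=\alpha'w_{a-1}+\del_{a-1}^*m'+\del_{a-1}^*(p'-\omega'),
\end{equation}
where $m=v\T_b\hat d+p-(y-\alpha)$ and $m'=-v\T_{a-1}\hat d'-p'$. These satisfy $\ee_bm=0$ and $\ee_{a-1}m'=0$. By the Poincar\'e inequality, $\|m\|\leq C\|y-\alpha\|$ and $\|m'\|\leq C\|y'-\alpha'\|$.

\emph{Step 3: estimates at the ends.} We treat the right end. The left end is the mirror image, with \eqref{eqn:move}, \eqref{eqn:leap} and $\beta^j$ reflected.

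Clearly $\|\omega\|\leq\En^{1/2}$. The functions $\tau^xd$, $0\leq x<\ell$, are projections of $\Psi$ onto orthogonal subspaces. So \eqref{eqn:Psi} gives
\begin{equation}\label{eqn:alpha}
\|\alpha\|\leq C\|d\|\leq Ce_j\ell .
\end{equation}
By \eqref{eqn:step} and \eqref{eqn:alpha},
\[
\|y-\alpha\|^2=\|y\|^2-\|\alpha\|^2\leq\|\alpha_{a,b+1}\|^2-\|\alpha_{a,b}\|^2+C\ell\En .
\]
This telescopes in $b$. Hence the average of $\|m\|$ over $b$ is at most $C(\ell\En)^{1/2}$.

Now let $h$ depend only on sites in $[a-\ell,b)$. Then $hw_b=\dv\sigma_h+h\tau^bQ_j$, where $\sigma_h$ is $h$ times the translate of $\beta^j$ by $b$. Lemma \ref{lem:static} gives $\|\bar\sigma_h\|\leq C\mm_n\|h\|$. If in addition $\ee[h|\F_{[a,\infty)}]=0$, then, because $b-a>2\ell$,
\begin{equation}\label{eqn:supp}
\ee\bar\sigma_h=0,\qquad\text{and}\qquad\Delta_i\bar\sigma_h=0\ \text{ unless }|i-j|\leq C .
\end{equation}
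This additional property holds for $\delta\alpha=\alpha_{a-\ell,b}-\alpha_{a,b}$ and for $\delta p=p_{a-\ell,b}-p_{a,b}$. For $h=p$ and for $h=\delta p$ we have
\[
\|h\|^2=\ee[hw_b\Psi]=\ee[\zeta\bar\sigma_h]+\O(e_j\|h\|).
\]
We deduce that $\|p\|\leq C\mm_n\En^{1/2}$ and, using \eqref{eqn:supp}, that $\|\delta p\|\leq C\mm_ne_j$.

Let $\eps_j=1+\En^{1/2}+\mm_ne_j$. Say that $X$ is \emph{admissible} if $X=\dv\sigma+r$ with range $C\ell$ and
\[
\|\Delta_i\bar\sigma\|\leq C\eps_j2^{-|i-j|/4}\ \text{ for all }i,\qquad|\sigma|_1\leq n^C,\qquad\|r\|\leq C\eps_j\ell^{-3/2}.
\]
We claim that $\ell^{-1}\mathrm{Av}(\Xi_{a-\ell,b}-\Xi_{a,b})$ is admissible. There are three kinds of terms in \eqref{eqn:Xi}.
\begin{itemize}
\item For $\ell^{-1}\delta\alpha\,w_b$, use \eqref{eqn:alpha} and \eqref{eqn:supp}.
\item For $\ell^{-1}\del_b^*\omega$ and $\ell^{-1}\del_b^*\delta p$, use \eqref{eqn:move} with $I=b+I_j$, and then \eqref{eqn:elem}.
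\item For $\del_b^*m=(\del_b^*)^2\T_bm$, use \eqref{eqn:leap} with $k=2$. The remainder has norm at most $C\|m\|/\ell$. By \eqref{eqn:elem}, the piece $\sigma^{i'}$ contributes at most $C2^{\min(i,i')/2}\|m\|$ to $\Delta_i\bar\sigma$, and nothing if $i>j+C$. Summing over $i'<j$ gives $C2^{-|i-j|/4}\ell^{1/2}\|m\|$. Now divide by $\ell$ and average over $b$.
\end{itemize}
In the same way $\ell^{-1}\mathrm{Av}(\Xi'_{a-\ell,b}-\Xi'_{a-\ell,b-\ell})$ is admissible. Without taking differences, the same constructions give
\begin{equation}\label{eqn:crude}
\ell^{-1}\mathrm{Av}\,\Xi'_{a,b}=\dv\sigma_0+r_0,\qquad|\sigma_0|_1+\ell^{3/2}\|r_0\|\leq n^C .
\end{equation}
Finally, the functions $d'_{a,b}-d'_{a,b-1}$ for different $(a,b)$ are projections of $\Psi$ onto orthogonal subspaces. So the last term of \eqref{eqn:box} contributes a function of norm at most $C\ell^{-3}\|\Psi\|$ to $\LL f^j$. This is admissible as well.

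\emph{Step 4: the equation for $f^j$.} We have $\Xi'_{a-\ell,b-\ell}=\tau^{-\ell}\Xi'_{a,b}$. Hence there is a probability vector $(\eta_x)$ and an admissible $\dv\sigma+r$ such that
\[
\LL f^j+\sum_x\eta_xw_x=\dv\sigma+r+(\tau^{-\ell}-1)(\dv\sigma_0+r_0).
\]
Substitute $w_x=\tau^x(\dv\beta^j+Q_j)$. The function $r-\sum_x\eta_x\tau^xQ_j$ is null, because all other terms are. We apply Lemma \ref{lem:push}(1) to it. The difference of the two translates of $\sigma_0$ contributes nothing to $\bar\sigma$. To $(\tau^{-\ell}-1)r_0$ we apply Lemma \ref{lem:push}(2), followed by Lemma \ref{lem:push}(1) for the null remainder.

The outcome is an identity $\LL f^j+\dv J^j=\rho^j$ of range $R$, in which
\begin{gather*}
|J^j|_1\leq n^CK,\qquad\|\rho^j\|\leq n^C(K\ell/R)^{1/4}R^{-3/2}\leq K^{-13}R^{-3/2},\\
\|\bar J^j-\ee\bar J^j-\bar\beta^j-\mathfrak e^j\|\leq K^{-1/3},
\end{gather*}
where $\mathfrak e^j$ is centered and $\|\Delta_i\mathfrak e^j\|\leq C\eps_j2^{-|i-j|/4}$.

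We also need the gradient of $f^j$. For $a\leq x<b$ we have $\nabla_x\Psi_{a,b}=\ee[\tau^x\zeta|\F_{[a,b]}]$. The two boundary components have norm at most $Ce_j\ell$. This follows from \eqref{eqn:step} and \eqref{eqn:alpha}, since $\|\omega\|\leq\sum_{i\leq j+C}\|\Delta_i\zeta\|\leq C\ell^{1/4}e_j$. In particular $|\nabla f^j|_1\leq C\En^{1/2}$.

The interior part of $\overline{\nabla\Psi_{a,b}}$ multiplies the Hoeffding component of $\zeta$ on a set $S$ by the number of translates of $[a,b]$ containing $S\cup\{0,1\}$. This number is nondecreasing and $1$-Lipschitz in $b-a$. So the multiplier for $f^j$ lies in $[0,1]$, and
\begin{equation}\label{eqn:gradj}
\|\overline{\nabla f^j}\|\leq\|\ee[\zeta|\G_{j+3}]\|+Ce_j .
\end{equation}

\emph{Step 5: averaging over scales.} Let $f,J,\rho$ be the averages of $f^j,J^j,\rho^j$ over $j\in\mathcal I$. Then \eqref{eqn:qf} follows from \eqref{eqn:qfj} and \eqref{eqn:gradj}. By orthogonality of the $\Delta_i$ and Young's inequality,
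\[
\Big\|\frac1M\sum_j\mathfrak e^j\Big\|^2\leq\frac C{M^2}\sum_j\eps_j^2\leq C\Big(\frac{\mm_n^2A}{M^2}+\frac{1+\En}M\Big).
\]
With $i=\lfloor\log_2R\rfloor$, Lemma \ref{lem:static} gives $\|\bar\beta^i-\bar\beta^j\|^2\leq C(\gamma^2M+2^{-j})$.

To find $\ee\bar J$, test the equation against $X=-\sum_{|x|\leq2R}x\bar u_x$, for which $\nabla_yX=1$ when $|y|\leq R+1$. We have $\ee[X\LL f]=\sum_x\ee[f(s_x-v\bar u_x)]=q(f)$. Therefore
\[
|\ee\bar J+q(f)|=|\ee[X\rho]|\leq CK^{-13}.
\]
This proves \eqref{eqn:defect}. The remaining bounds in Definition \ref{def:corr} follow from Steps 1 and 4 and \eqref{eqn:apriori}.

Finally, pairing the equation with $f$ gives $\frac12\|\overline{\nabla f}\|^2=\ee[\overline{\nabla f}\,\bar J]-(f,\rho)$. Here $|(f,\rho)|\leq CR\|f\|\|\rho\|\leq K^{-2}$. By Lemma \ref{lem:static}(3), $\ee[\overline{\nabla f}\,\bar\beta^i]=(f,w_0-Q_i)=q(f)$. As $\ee\overline{\nabla f}=0$, this yields \eqref{eqn:energy}.
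\end{proof}

\section{Growth of the diffusivity}\label{sec:growth}

\subsection{A differential equation across scales}

\begin{prop}\label{prop:ode}
If $\gamma\neq0$, then $1+2q_j=D(4^j)+\tilde\O(n^{3/8})$ for $n/2\leq j\leq n$. In particular $\En\leq Cn^{1/2}$.
\end{prop}

\begin{proof}
Let $M=\lceil n^{1/4}\rceil$, $\ 3M\leq j\leq n-\Lambda$ and $\ell\in[2^j,2^{j+1}]$. Put
\[
A_j=\sum_{|i-j|\leq2M}e_i^2,\qquad E_j=\sum_{|i-j|\leq6\Lambda}e_i^2 .
\]
Take $\xi=\xi[\phi_0]$, $\ H_0(\xi)=\xi^3-3\chi\|\phi_0\|^2_{L^2(\rr)}\xi$ and $G=\ell^{1/2}H_0(\xi)$. Define
\[
Y(\ell)=-\int_0^1(F^*,\Ls G)\,\d z .
\]
Since $\Ls G$ is null, Lemma \ref{lem:poinc} gives $Y(\ell)\lesssim e_j$. We compute $Y$ in two ways.

\emph{First computation.} Let $f$ be the corrector of Proposition \ref{prop:loc} for the $M$ integers ending at $j-60\Lambda$, and let $\eps(j)$ be its defect. Integrate \eqref{eqn:two} over $z\in[0,1]$ and pair it with $F^*$. The $\del_z$ term becomes $v(\tau-1)(G-\tilde f)$. It is null, and its pairing vanishes.

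By \eqref{eqn:adj}, the $L$ term gives $-\int_0^1q(G-\tilde f)\,\d z$. Since $\ee[Gw_x]=\gamma\del_x^3G$,
\[
\int_0^1q(G)\,\d z=6\gamma\int\phi_0^3=\frac{\sqrt3\,\gamma}\pi+\O(K^{-1}).
\]
We have $|\ee H_0'(\xi)|\leq K^{-1}$. Independence and $\ee f=0$ then give $q(\tilde f)=q(f)\sum_x\ee g_x^\circ=\O(K^{-c})$.

The integrated remainder $r$ is null, so it contributes $\tilde\O(e_j)$ by Lemma \ref{lem:poinc}. For the flux, $\bar\sigma$ is $\G_{j+\Lambda}$-measurable with norm $\tilde\O(1+\eps(j))$. Its conditional expectation given $\G_{j-6\Lambda}$ is constant up to $K^{-c}$. Altogether,
\begin{equation}\label{eqn:first}
(1+2q(f))Y(\ell)=\frac{\sqrt3\,\gamma}\pi+\tilde\O\big((1+\eps(j))E_j^{1/2}+K^{-c}\big).
\end{equation}

\emph{Second computation.} Let $p_x=\ell^{-1}\phi_0((x-z)/\ell)$, and define
\[
\mathcal C_\ell=\int_0^1\sum_{x_1,x_2,x_3\text{ distinct}}\ \prod_{k=1}^3p_{x_k}\bar u_{x_k}\,\d z,\qquad X(\ell)=(F^*,w_0-\gamma v^3\mathcal C_\ell).
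\]
The function $\mathcal C_\ell$ has order $3$, with $c_3(\mathcal C_\ell)=\chi^3+\O(K^{-1})$, while $c_3(Q_j)=\gamma$. Lemma \ref{lem:poinc} and \eqref{eqn:qf} give
\begin{equation}\label{eqn:Xq}
X(\ell)-q_j\lesssim e_j+K^{-c},\qquad X(\ell)-q(f)\lesssim(MA_j)^{1/2}+K^{-c}.
\end{equation}

With $\eta=\sum p_x\bar u_x$, the integrand of $\mathcal C_\ell$ is $\eta^3-3\eta\sum p_x^2\bar u_x^2+2\sum p_x^3\bar u_x^3$. It differs from $\ell^{-3/2}H_0(\xi)$ by $\tilde\O(\ell^{-2})$ in $L^2$, and this remains true after applying $\ell\del_\ell$. Up to the cutoff, $\phi_0''=-\phi_0-x\phi_0'$ and $\|\phi_0'\|^2_{L^2(\rr)}=\frac12\|\phi_0\|^2_{L^2(\rr)}$. Hence, up to negligible terms,
\[
\ell\del_\ell\big(\ell^{-3/2}H_0(\xi)\big)=\ell^{-3/2}\big(3\chi\|\phi_0\|_{L^2(\rr)}^2\xi+H_0'(\xi)\,\xi[\phi_0'']\big)=2\chi\Ls G,
\]
where the last step is \eqref{eqn:ou}. So $\ell\del_\ell\mathcal C_\ell-2\chi\int_0^1\Ls G\,\d z$ is negligible, and it has order $3$. By Lemma \ref{lem:poinc},
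\begin{equation}\label{eqn:second}
\ell X'(\ell)=2\gamma v^2Y(\ell)+\O(K^{-c}).
\end{equation}

\emph{Integration.} Combining \eqref{eqn:first}, \eqref{eqn:Xq} and \eqref{eqn:second},
\[
\ell\del_\ell(1+2X)^2=\frac{8\sqrt3}\pi\gamma^2v^2+\tilde\O\big((1+\eps(j))E_j^{1/2}+(MA_j)^{1/2}e_j+K^{-c}\big).
\]
As $\gamma=-v\psiV_3(\theta)/6$, the constant on the right equals $\ell\del_\ell D(\ell^2)^2$. We have $\sum_jE_j\lesssim\En$ and $\sum_jA_j\leq CM\En$. By \eqref{eqn:defect}, $\sum_j\eps(j)^2\leq Cn(\En/M+M)$. At the initial scale, \eqref{eqn:apriori} gives $X(2^{3M})^2\lesssim1+M\En$. Integrating and using Cauchy-Schwarz,
\begin{equation}\label{eqn:int}
(1+2X(\ell))^2=D(\ell^2)^2+\tilde\O\big(n^{3/8}\En+n^{5/8}\En^{1/2}+n^{1/4}\big).
\end{equation}

By \eqref{eqn:apriori} and Lemma \ref{lem:poinc}, $2X(2^{n-\Lambda})=\En+\tilde\O(1+\En^{1/2})$. Inserting this in \eqref{eqn:int} shows that $\En\leq Cn^{1/2}$. The error in \eqref{eqn:int} is therefore $\tilde\O(n^{7/8})$. The continuous function $1+2X$ then has no zero in $[2^{n/2},2^{n-\Lambda}]$, and it is positive at the right endpoint. We may thus take square roots, and \eqref{eqn:Xq} gives the claim for $j\leq n-\Lambda$. The last $\Lambda$ values of $j$ follow from $|q_{j+1}-q_j|\leq Cn^{1/4}$.
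\end{proof}

\subsection{Proof of Proposition \ref{prop:good}}

\emph{The case $\gamma\neq0$.} We first show that little energy lies near the top scale. Let $M=\lceil n^{1/4}\rceil$. By the pigeonhole principle, there are $M$ consecutive integers in $[n-2n^{7/8},n-n^{7/8}]$ with $A\leq Cn^{-1/8}$. The corresponding corrector has $\eps^2\leq Cn^{3/8}$. By Proposition \ref{prop:ode} it satisfies $2q(f)=\En+\tilde\O(n^{3/8})$. Then \eqref{eqn:qf} and \eqref{eqn:energy} give
\[
\|\ee[\zeta|\G_{j_1+3}]\|^2\geq\En-Cn^{7/16}.
\]

Consequently $A\leq Cn^{7/16}$ for the $\lceil n^{23/48}\rceil$ integers ending at $n-10$. For this second window, \eqref{eqn:defect} gives $\eps^2\leq Cn^{23/48}$. By \eqref{eqn:qf} and Proposition \ref{prop:ode}, $D=D(4^n)+\tilde\O(n^{3/8})$, which is of order $n^{1/2}$. Hence $\eps^2\leq Cn^{-1/48}D$, and \eqref{eqn:energy} gives the remaining estimate.

\emph{The case $\gamma=0$.} Now $\En\leq C$. Apply Proposition \ref{prop:loc} to the integers in $[n/2,n-10]$. This gives $\eps\leq Cn^{-1/2}$ and $\|\overline{\nabla f}\|^2=2q(f)+\O(n^{-1/2})$.

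To see that $q(f)$ converges, let $F_m$ solve \eqref{eqn:gal} with $n$ replaced by $m\geq2n$, and let $\En_m$ be its energy. Pair \eqref{eqn:corr} with $F_m^*$. By Lemma \ref{lem:poinc}, both $(F_m^*,\rho)$ and $(F_m^*,Q_i)$ are $\O(K^{-1})$, since $\rho$ and $Q_i$ have order $4$. Thus \eqref{eqn:adj} gives
\[
q(f)=(F_m^*,w_0)+\O(n^{-1/2})=\En_m/2+\O(n^{-1/2}),
\]
uniformly in $m$. So $(\En_m)$ is a Cauchy sequence, and $D=D_*+\O(n^{-1/2})$ with $D_*:=1+\lim_m\En_m$.

If $D_*=1$, then letting $m\to\infty$ in \eqref{eqn:gal} shows that $q(g)=0$ for all local $g\in H^1$. Hence $w=0$, that is, $V$ is quadratic. Conversely, $w=0$ gives $F_m=0$. \qed

\appendix

\section{Well-posedness, stationarity and time reversal}\label{a:burke}

Let $(V,\theta)$ be confining. The function $(V'(x)+\theta)\operatorname{sign}(x)$ is bounded below. So for every continuous path $b$, the equation $u(t)=b(t)-\int_0^t(V'(u)+\theta)\,\d t'$ has a unique global solution \cite[Lemma A.1]{LNS}. Solving the equations one after another gives well-posedness of \eqref{eqn:system}.

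More generally, fix $x_0<0<x_1$. Let the increments of $h_{x_0}$ be a standard Brownian motion. For $x_0<x\leq x_1$, let $\d h_x=-s_x\d t+\d B_x$ and $h_x-h_{x-1}=\bar u_x$, with $u(0)$ of product law. Normalize by $h_0(0)=0$. The next lemma follows the proof of Burke's property in \cite{OY} and the forward-backward martingale argument of \cite{LZ}.

\begin{lemma}\label{lem:burke}
The process $u$ is stationary, and $(h_N(t))_{N\geq1,t\geq 0}$ has the law of $(\overline W_{N,t})$. Suppose $X_t=\dv\sigma_t+r_t$, where $X$, $\sigma$ and $r$ are square integrable in time and configuration, and involve only sites in $(x_0+1,x_1)$. Then
\begin{equation}\label{eqn:ito}
\Big\|\int_0^TX_t(u(t))\,\d t\Big\|\leq2\Big(\int_0^T\sum_y\|\sigma_{t,y}\|^2\d t\Big)^{1/2}+\int_0^T\|r_t\|\,\d t .
\end{equation}
\end{lemma}

\begin{proof}
We identify $h_x$ and the Brownian motions with their increments on $[0,T]$. Define $\d\hat B_{x-1}=\d h_{x-1}+s_x\d t$.

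Suppose that $h_{x-1}$ is a standard Brownian motion. Then $\d u_x=-s_x\d t+\d(B_x-h_{x-1})$ defines a stationary reversible diffusion. It is independent of $B_x+h_{x-1}=h_x+\hat B_{x-1}$. By reversibility, $h_x-\hat B_{x-1}=u_x-\int s_x\,\d t$ is a Brownian motion of variance $2$, independent of $u_x(T)$. Hence $h_x$ and $\hat B_{x-1}$ are independent standard Brownian motions, independent of $u_x(T)$.

By induction on $x$, the objects $h_{x_1}$, $(\hat B_x)$ and $(u_x(T))$ are all independent. This proves stationarity. It also shows that $h_0$ is a Brownian motion, independent of $(u_x(0),B_x)_{x\geq1}$. It can therefore play the role of $-B_0$ in \eqref{eqn:system}.

Backward in time, $u$ solves the reflected system driven by $h_{x_1}$ and the $\hat B_x$. So it is adapted to the backward filtration generated by these and $u(T)$. For $\sigma\in C_c^\infty$, the backward and forward It\^o integrals of $\sigma(u)$ against $h_y$ differ by $\int\nabla_y\sigma\,\d t$. Since $\d h_y=-s_y\d t+\d B_y=-s_{y+1}\d t+\d\hat B_y$, we find
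\[
\int\nabla_y^*\sigma\,\d t=\int\sigma\,\d B_y-\int\sigma\,\d\hat B_y,
\]
where the last integral is backward. The It\^o isometry gives \eqref{eqn:ito} for $C_c^\infty$ fluxes that are piecewise constant in time. By truncation and mollification, these are dense in the graph norm of $\dv$. The general case follows.
\end{proof}

\section{Negativity of $\psiV_2(\theta)$}\label{a:psi2}

\begin{proof}[Proof of Proposition \ref{prop:oy}]
A potential of O'Connell-Yor type satisfies $V'''\leq0$ and $V'\leq0$. Thus $w$ is a concave function which is not identically zero. By \eqref{eqn:wmom} it is orthogonal to affine functions.

The interval $\{w>0\}$ must be nonempty and bounded. Otherwise the product of $w$ with some nonzero affine function would be nonnegative with mean zero. Call this interval $(a,b)$. By \eqref{eqn:wmom},
\[
v\psiV_2(\theta)=\ee[w_0\bar u_0^2]=\ee[w_0(u_0-a)(u_0-b)]<0 .\qedhere
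\]
\end{proof}

\end{document}
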